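\documentclass[leqno,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\J{\mathsf J}
\newcommand\Js{\mathsf J_{\mathrm{sl}}}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\pt{\mathrm{pt}}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}

\newtheorem{Main}{Theorem}
\newtheorem{MainCor}[Main]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title{Rank $r$ DT theory is linear in rank $0$}
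\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
On any polarised Calabi-Yau 3-fold, we write the generalised DT invariants of every rank $r\ge1$ as universal \emph{linear} combinations of integer invariants counting stable 2-dimensional sheaves in one divisor class. The formulae known before were polynomial.

A closed identity of generating series lowers the rank by one. The products it creates are then removed by wall crossing for rank 1 sheaves with torsion.
\end{abstract}
\maketitle

Throughout, $(X,\cO(1))$ is a smooth polarised complex projective 3-fold with $K_X\cong\cO$ and $H^1(\cO)=0$. For $v$ in the numerical Grothendieck group $K(X)$, let $\J(v)\in\Q$ denote the Joyce-Song count \cite{JS} of Gieseker semistable sheaves of class $v$.

Assuming a Bogomolov-Gieseker inequality, Feyzbakhsh and Thomas proved that for $v$ of positive rank $\J(v)$ is a universal polynomial in invariants of rank 0 and dimension 2 \cite{FT2}, and also in invariants of rank 1 \cite{FT3}. Li-Liu-Perry-Zhao \cite{LLPZ} and Rekuski \cite{Re} have since removed the assumption. We show that \emph{both polynomials can be taken to be linear}.

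Put $H:=c_1(\cO(1))$ and $\tau:=\#H^2(X,\Z)_{\mathrm{tors}}$. By the \emph{type} of $X$ we mean the ring $H^{2*}(X,\Q)$ with its pairing, the lattice $K(X)$ inside it, $c_2(X)$, $H$ and $\tau$.

\begin{Main}\label{main}
Let $v\in K(X)$ have rank $\ge1$. There are finitely many rank $1$ classes $u_i$ with $\ch_1(u_i)=0$ and numbers $a_i\in\Q$, depending only on $v$ and the type of $X$, such that for $n\gg0$
\begin{equation}\label{linear}
\J(v)\ =\ \sum_ia_i\,\J(u_i)\ =\ \sum_i\frac{(-1)^{\chi(u_i(n))-1}\,a_i}{\tau\,\chi(u_i(n))}\ \J(\alpha_i),\qquad\alpha_i:=u_i-[\cO(-n)].
\end{equation}
The classes $\alpha_i$ have rank $0$ and the same first Chern class $nH$. They contain no strictly semistable sheaves, so $\J(\alpha_i)\in\Z$.

The same holds with $\J(v)$ replaced by any product $\J(v_1)\cdots\J(v_k)$, where each $v_j$ has rank $\ge1$, or rank $0$ and dimension $2$.
\end{Main}

As in \cite{FT2}, the content is that the coefficients carry no enumerative information. We prove \eqref{linear} as an identity in a ring given by generators and relations. The $u_i$ and $a_i$ can be found by an algorithm whose only inputs are $v$, the type and one constant $C$, described in Section \ref{weak}.

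Linearity is not a formal consequence of polynomiality. It has the following consequence for 3-folds whose types have been identified.

\begin{MainCor}\label{indep}
The 3-folds of a given type give rise to finitely many distinct rank $1$ theories $u\mapsto\J(u)$, and these are linearly independent. If there are $k$ of them, then one list $\alpha_1,\dots,\alpha_k$ can be used in \eqref{linear} for all $v$. Every rational number determined by the rank $1$ theory is a universal linear combination of $\J(\alpha_1),\dots,\J(\alpha_k)$.
\end{MainCor}

By the GW/DT correspondence \cite{Pa}, the last statement covers the Gromov-Witten and Gopakumar-Vafa invariants.

\subsection*{Lowering the rank}
The idea of \cite{FT1,FT2}, building on work of Mochizuki, Joyce-Song and Toda \cite{To1}, is to trade a sheaf $F$ of class $v$ for the cokernels of maps $\cO(-n)\to F$. We use the same class $v_n=v-[\cO(-n)]$, but replace the induction over walls by one factorisation in the style of \cite{KS}. Take the ordered product of the generating series of slope semistable sheaves, and split it into two factors according to the sign of a linear function vanishing on $v_n$. We show that this formal splitting agrees with a Harder-Narasimhan filtration by sheaves, up to an error which counts exactly the cokernels $F/\cO(-n)$.

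The result, Theorem \ref{lower}, is a closed formula for rank $r$ invariants in terms of invariants of lower rank. For $r=1$ it is the formula of \cite{FT1}. Explicit formulae in rank 2 were found by Feyzbakhsh \cite{Fe}, assuming the conjecture of \cite{BMT}.

\subsection*{Removing products}
The main new step is to write a product $\J(u)\J(\alpha)$, with $u$ of rank 1 and $\alpha$ of rank 0, as a linear combination of rank 1 invariants. For this we use the class $u+\alpha(-n)$. For $u=[\cO]$ this is, up to duality and twisting, the class studied in \cite{FT3}; related wall crossing formulae in Picard rank 1 appear in \cite{A1,A2}.

For general $u$ the product we want appears in the wall crossing formula together with others, in which curves and points have moved between $u$ and $\alpha$. We separate the curve classes by twisting $u$ by a suitable line bundle. This cannot separate the points, so we sum over them in a variable $q$. The resulting rank 1 series turn out to span a ring which is closed under $q\frac d{dq}$, and this operator recovers their individual coefficients.

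\subsection*{Plan}
Section \ref{weak} recalls tilt stability and the inequality of \cite{LLPZ}, and deduces bounds on Chern characters. Sections \ref{cok} and \ref{halphen} analyse the classes $v_n$ and $u+\alpha(-n)$. Section \ref{inv} turns the results into two identities between invariants, from which Section \ref{lin} deduces Theorem \ref{main} by algebra. We do not use the polynomial formulae of \cite{FT2,FT3}.

\subsection*{Outlook}
S-duality predicts that the rank 0 invariants with fixed $\ch_1$ are the coefficients of a vector valued mock modular form; see \cite{A2}. Formula \eqref{linear} makes $\J(v)$ a linear functional of one such series. We do not have a closed expression for the $a_i$, and we do not know whether in rank $\ge2$ a single term can suffice, as it does in rank 1. We do not treat refined invariants.

\section{Weak stability conditions}\label{weak}

Put $h:=H^3$, identify classes with their Chern characters, and let $\pt$ be the class of a point. Define linear functions on $K(X)$ by
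$$
(c,\,s,\,d)\ :=\ \tfrac1h\big(\ch_1\!.H^2,\ \ch_2\!.H,\ \ch_3\big),
$$
and let $c^x,s^x,d^x$ be the same functions of $e^{-xH}\ch$. Let $H^\perp$ be the lattice of $G\in H^2(X,\Z)/\mathrm{tors}$ with $G.H^2=0$. By the Hodge index theorem $|G|^2:=-G^2.H/h$ is positive definite on it.

The slope of a sheaf is $\mu:=c/\rk$, or $+\infty$ in rank 0. We write $\mu^\pm$ for its extreme Harder-Narasimhan slopes. On rank 0 sheaves we also use $\nu:=s/c$, which is $+\infty$ in dimension $\le1$. \emph{Slope semistable} will mean torsion-free and $\mu$-semistable, or of pure dimension 2 and $\nu$-semistable.

Let $\cA_t$ be the tilted heart of \cite{BMT,BMS}. Its objects $E$ have cohomology in degrees $-1$ and $0$, with $\mu^+(\cH^{-1}E)\le t<\mu^-(\cH^0E)$, and satisfy $c^t(E)\ge0$. Given real numbers $t,K$ with $t^2>2K$, set
\begin{equation}\label{lambda}
\rho:=\sqrt{t^2-2K},\qquad a:=t-\rho,\qquad b:=t+\rho,\qquad\lambda:=s-tc+K\rk.
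\end{equation}
The function $t+\lambda/c^t$ on $\cA_t$, read as $+\infty$ when $c^t=0$, is the slope $\nu_{t,w}$ of \cite{FT2} for $w=t^2-K$. We call its semistable objects \emph{$\lambda$-semistable}. Objects of $\cA_t$ with $c^t=0$ have $\lambda\ge0$. A torsion-free sheaf of rank 1 has $s\le\frac12c^2$, that is,
\begin{equation}\label{rk1}
\lambda\ \le\ \tfrac12(c-a)(c-b).
\end{equation}

\begin{Thm}[{\cite[Theorem 1.1]{LLPZ}}]\label{BGthm}
There is a constant $C>0$, depending only on $(X,H)$, such that every $\lambda$-semistable $E\in\cA_t$ with $\lambda(E)=0$ and $c^t(E)>0$ satisfies
\begin{equation}\label{BG}
d\ \le\ \tfrac23ts-\tfrac13Kc+Cc^t.
\end{equation}
\end{Thm}

To compare with \cite{LLPZ}, take $(\alpha,B)=(\rho,tH)$ there. When $\lambda(E)=0$ their inequality reads $d^t\le\frac16\rho^2c^t+C\sqrt{(c^t)^2-\rho^2\rk^2}$. Bounding the square root by $c^t$ and substituting $s=tc-K\rk$ gives \eqref{BG}.

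We enlarge $C$ to an integer such that $C|G|H+G$ is nef for all $G\in H^\perp$, and call it \emph{a constant for $X$}. All thresholds $n\gg0$ and all implied constants $O(\,\cdot\,)$ in Sections \ref{cok} and \ref{halphen} can be computed from the type, $C$ and the classes that have been fixed.

For any $x\in\Q$ everything above remains true with $c^x,s^x,d^x$ in place of $c,s,d$, since this only translates $t$ and all slopes by $x$. We call this \emph{normalising at $x$}.

Cutting the Harder-Narasimhan filtration of $E\in\cA_t$ gives a canonical exact sequence
$$
0\to E_+\to E\to E_-\to0
$$
in $\cA_t$. The factors of $E_+$ have slope $>t$ and those of $E_-$ have slope $\le t$. So $\lambda(E_+)>0$ if $c^t(E_+)>0$, and all subobjects of $E_-$ have $\lambda\le0$. If $E\ne0$, $E_+=0$ and $\lambda(E)=0$, then $E$ is $\lambda$-semistable and \eqref{BG} applies to it. Put
$$
\cC\ :=\ \big\{E\in\cA_t\ \colon\ \mu^+(\cH^{-1}E)\le a,\ \ \mu^-(\cH^0E)\ge b\big\}.
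$$
The inequality in the next lemma is the basic estimate of \cite{FT1,FT2}.

\begin{Lem}\label{split}
If $E\in\cC$ then $E_\pm\in\cC$ and
\begin{equation}\label{est}
c^b(E)\ \ge\ (b-a)\big(\rk\cH^{-1}E_++\rk\cH^{-1}E_-\big).
\end{equation}
Moreover $\Hom(Z,E_-)=0$ for all sheaves $Z$ of dimension $\le1$, and $\cH^{-1}E_-$ is reflexive.
\end{Lem}

\begin{proof}
A $\lambda$-semistable object of finite slope $\sigma$ stays semistable, and in the tilted heart, along its whole numerical wall \cite[Lemma 4.3]{BMS}. Hence it satisfies
$$
\mu^+(\cH^{-1})\le\sigma-\sqrt{(\sigma-t)^2+\rho^2},\qquad\mu^-(\cH^0)\ge\sigma+\sqrt{(\sigma-t)^2+\rho^2}\,;
$$
see also \cite[Section 2.2]{LLPZ}. Both bounds increase with $\sigma$, and they equal $a$ and $b$ at $\sigma=t$. In slope $+\infty$ the sheaf $\cH^0$ is torsion. So $\mu^-(\cH^0E_+)\ge b$ and $\mu^+(\cH^{-1}E_-)\le a$. Since $\cH^{-1}E_+\subseteq\cH^{-1}E$ and $\cH^0E_-$ is a quotient of $\cH^0E$, we get $E_\pm\in\cC$. Every object of $\cC$ has $c^b\ge(b-a)\rk\cH^{-1}$, which gives \eqref{est}.

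A sheaf $Z$ of dimension $\le1$ is $\lambda$-semistable of slope $+\infty$, so it has no maps to $E_-$. Finally, if $L=\cH^{-1}E_-$ then $L^{**}/L\subseteq L[1]\subseteq E_-$ in $\cA_t$, so $L=L^{**}$.
\end{proof}

\begin{Cor}\label{test}
Let $0\ne E\in\cC$ be a sheaf with no subsheaves of dimension $\le1$, such that $\lambda(E)=0$ and $c^b(E)<b-a$. Suppose $\lambda(F)\le0$ for all subsheaves $F\subseteq E$ with $\mu^-(F)\ge b$. Then $E$ satisfies \eqref{BG}.
\end{Cor}

\begin{proof}
By \eqref{est} both $E_\pm$ are sheaves, so $E_+$ is a subsheaf with $\mu^-\ge b$. If it were nonzero it would have $c^t>0$, and so $\lambda>0$.
\end{proof}

This gives the following variants of bounds in \cite[Section 2 and Appendix B]{FT2}.

\begin{Prop}\label{bounds}
Let $E$ be slope semistable of class $\gamma$, and let $G\in H^\perp$.
\begin{enumerate}
\item[(a)] If $E$ has rank $r>0$ and slope $\mu$, then $H.(\ch_1^2-2r\ch_2)\ge0$, so $s^\mu\le0$, and
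$$
d^\mu\ \le\ \big(\tfrac23|s^\mu|+Cr\big)\big(2rh|s^\mu|+1\big).
$$
\item[(b)] If $E$ has rank $1$ and $\gamma=e^{\ch_1}(1,0,-\beta,*)$, then $|G.\beta|\le C|G|\,H.\beta$.
\item[(c)] If $E$ has rank $0$, then $|G.H.\ch_1|\le C|G|\,H^2.\ch_1$ and
$$
d(\gamma e^G)\ \le\ \tfrac12c\,\big(|\nu|+C|G|\big)^2+\tfrac1{24}c^3+Cc,\qquad\text{where }c=c(\gamma),\ \nu=\nu(\gamma).
$$
\end{enumerate}
\end{Prop}

\begin{proof}
(a) The first claim is Bogomolov's inequality. Normalise at $\mu$. The bound on $d$ is superadditive in $(r,|s|)$, so we may assume $E$ is $\mu$-stable. Take $K=|s|/r$ and $t=-2rh|s|-1$. Then $\lambda(E)=0$, $\rho\ge1$ and $-1/(r^2h)<b\le0$, so $c^b(E)<b-a$. A nonzero subsheaf $F$ with $\mu^-(F)\ge b$ has slope 0 by discreteness. Hence $\dim E/F\le1$ and $\lambda(F)\le0$. Now apply Corollary \ref{test}.

Part (b) and the first claim of (c) hold because $C|G|H\pm G$ is nef.

For the rest of (c) take $t=\nu$ and $\rho>\frac c2$. Corollary \ref{test} applies, and letting $\rho\to\frac c2$ gives the case $G=0$. For general $G$, twisting by $\cO(G)$ changes the slope $\nu$ of any 2-dimensional sheaf by at most $C|G|$. So the Harder-Narasimhan slopes of $E(G)$ are within $C|G|$ of $\nu$. Add up the case $G=0$ over its factors.
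\end{proof}

\begin{Def}
A class $\gamma$ of positive rank is \emph{allowed} if all its twists $\gamma e^D$ by line bundles satisfy (a) and, in rank 1, (b). A class of rank 0 is \emph{allowed} if $c>0$ and it satisfies (c).
\end{Def}

So slope semistable sheaves have allowed classes. Now fix $t$, and a normalisation. We will use the following notation.
\begin{itemize}
\item $\cF_t$ is the category of rank 0 sheaves all of whose nonzero subsheaves have $\nu\le t$.
\item $\cT$ is the category of sheaves with $\mu^-\ge0$ whose torsion subsheaf lies in $\cF_t$.
\item $P\subset K(X)$ is the monoid generated by the allowed classes of positive rank with $c\ge0$ and the allowed classes of rank 0 with $\nu\le t$.
\end{itemize}
Both categories are closed under extensions, and objects of $\cT$ have classes in $P$.

\begin{Lem}\label{finite}
On allowed classes with fixed $(\rk,c,s)$ the function $d$ is bounded above, and only finitely many of these classes have $d$ above a given bound. Similarly, only finitely many tuples of generators of $P$ have a sum with fixed $(\rk,c,s)$ and with $d$ above a given bound.
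\end{Lem}

\begin{proof}
The upper bound on $d$ is part of the definition. The first inequality of (a) or (c), with the Hodge index theorem, leaves finitely many choices of $\ch_1$. Then $d(\gamma e^{\pm G})$ is bounded above for $G$ in a basis of $H^\perp$. Given a lower bound on $d(\gamma)$, this bounds each $G.\ch_2$, and so $\ch_2$.

For a tuple of generators, $\rk$ and $c$ are nonnegative, discrete and not both zero on each entry. So there are finitely many possibilities for them, and for the length of the tuple. Each $s$ is then bounded above, hence bounded because their sum is fixed. In the same way each $d$ is bounded.
\end{proof}

\section{Destabilising complexes are shifted line bundles}\label{cok}

Fix $v$ of rank $r\ge1$ and slope $\mu_0$. Normalise at $\mu_0$, so that $v$ has $(\rk,c,s,d)=(r,0,s_0,d_0)$. We assume $s_0\le0$, as otherwise $v$ is not allowed. With $m:=n+\mu_0$, the class $v_n:=v-[\cO(-n)]$ has
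$$
(\rk,c,s,d)\ =\ \big(r-1,\ m,\ s_0-\tfrac12m^2,\ d_0+\tfrac16m^3\big).
$$
In \eqref{lambda} we take
\begin{equation}\label{tK}
K:=3C-2s_0+1,\qquad t:=-\frac m2+\frac{s_0+K(r-1)}m\,.
\end{equation}
Then $\lambda(v_n)=0$ and $\lambda(\cO(-n))=\lambda(v)=s_0+Kr>0$. For $n\gg0$ it follows that
\begin{equation}\label{ab}
-m<a=-m+O(\tfrac1n),\qquad0>b=O(\tfrac1n).
\end{equation}
By discreteness, a sheaf of rank $\le r$ with $\mu^-\ge b$ has $\mu^-\ge0$, and a line bundle with $c\le a$ has $c\le-m$.

Let $\cL$ be the set of $\tau$ line bundles numerically equivalent to $\cO(-n)$. Their shifts $L[1]$ are $\lambda$-stable \cite[Corollary 3.11]{BMS} with $\lambda<0$, so $L[1]_+=0$. Let $\cS$ be the category of slope semistable sheaves of slope $0$, together with $0$. Their classes lie in $P_0:=P\cap\{c=0\}$, which does not depend on $n$. Classes in $P_0$ have $s\le0$ and, by superadditivity, satisfy the bound on $d$ in Proposition \ref{bounds}(a).

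We call $\gamma\in P_0$, or a sheaf in $\cS$ of class $\gamma$, a \emph{part of $v$} if $v-\gamma\in P_0$. There are finitely many such classes. They have $s(\gamma)\ge s_0$, so
\begin{equation}\label{part}
\lambda(\gamma)>0\quad\text{for every nonzero part $\gamma$ of $v$.}
\end{equation}

\begin{Prop}\label{JS}
For $n\gg0$ the following hold.
\begin{enumerate}
\item[(a)] No object of $\cA_t$ of class $v_n$ is $\lambda$-semistable.
\item[(b)] If $F\in\cS$ is a part of $v$ and $L\in\cL$, then $F_-=0$ and $\Ext^2(F,L)=0$.
\item[(c)] The sheaves $E\in\cT$ with $v_n-[E]\in P$ and $\cH^{-1}E_-\ne0$ are precisely the cokernels of the nonzero maps $L\to F$, for $L$ and $F$ as in \emph{(b)}.
\item[(d)] If $r=1$ then all slope semistable sheaves of class $v_n$ are slope stable. In this case one threshold for $n$ serves for all the classes $v+j\,\pt$, $j\ge0$.
\end{enumerate}
\end{Prop}

The numerical input is the following lemma, whose comparison of $\ch_3$ follows \cite{FT1,FT2}.

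\begin{Lem}\label{num}
Let $n\gg0$ and $E\in\cC$, with $v_n-[E]\in P_0$ and $\cH^{-1}E_-\ne0$. Suppose that $\cH^0E$ has no subsheaves of dimension $\le1$, and that $\cH^{-1}E$ is zero or lies in $\cL$. Then $\cH^{-1}E_-\in\cL$, while $E_+$ and $\cH^0E_-$ lie in $\cS$ and are parts of $v$.
\end{Lem}

\begin{proof}
We have $c^b(E)<2(b-a)$. So by Lemma \ref{split}, $F:=E_+$ is a sheaf and $L:=\cH^{-1}E_-$ is a line bundle. With $Q:=\cH^0E_-$ we get the exact sequence
$$
0\to\cH^{-1}E\to L\to F\to\cH^0E\to Q\to0.
$$
Here $\rk F+\rk Q\le r$, so $\mu^-(F),\mu^-(Q)\ge0$. Also $c(L)\le-m$. From $m=c(F)+c(Q)-c(L)$ we deduce $c(F)=c(Q)=0$ and $c(L)=-m$. Thus the torsion subsheaves of $F$ and $Q$ have dimension $\le1$, and the quotients by them lie in $\cS$. The map $\cH^{-1}E\to L$ is zero or an isomorphism. In both cases the torsion of $F$ embeds in $\cH^0E$, so $F\in\cS$.

Let $Z$ be the torsion subsheaf of $Q$. Write $c_1(L)=G-nH$ with $G\in H^\perp$, and put
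$$
y\ :=\ s(Z)+\tfrac12|G|^2\ \in\ \tfrac1{2h}\Z_{\ge0}.
$$
The preimage of $Z$ in $E_-$ is a subobject of class $[Z]-[L]$. Its $\lambda$ is $y-\lambda(v)$, so $y\le\lambda(v)=O(1)$.

We claim that $\chi(Z\otimes L^{-1})\le O(1)$. No nonzero subsheaf $Z'\subseteq Z$ lifts to $E_-$, so all of them have $\Ext^2(Z',L)\ne0$. In particular $Z$ is zero or of pure dimension 1. In the second case let $W\subseteq Z\otimes L^{-1}$ be the maximal destabilising subsheaf for the slope $\chi/s$. Its dual $\mathcal Ext^2(W,\cO)$ is semistable of the opposite slope, and has a nonzero section because $\Ext^2(W,\cO)\ne0$. The image of this section is $\cO_Y$ for a curve $Y$ with $s(\cO_Y)\le y$. By Proposition \ref{bounds}(a), $\chi(\cO_Y)=-\ch_3(I_Y)\ge-O(1)$. This bounds the slope of $W$ above and proves the claim. Since $|G.\ch_2(Z)|\le Ch|G|s(Z)$, it follows that
$$
d(Z)\ \le\ -m\,s(Z)+O(1).
$$

Now $v_n=\gamma+[Z]-[L]$, where $\gamma:=[F]+[Q/Z]+(v_n-[E])\in P_0$ has rank $r$. Comparing $s$ gives $s(\gamma)=s_0-y=O(1)$, so $d(\gamma)\le O(1)$. As $d(L)=-\frac16m^3+\frac12m|G|^2+O(1)$, comparing $d$ gives
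$$
d_0\ \le\ -my+O(1).
$$
For $n\gg0$ this forces $y=0$. Therefore $Z=0$, $G=0$ and $\gamma=v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{JS}]
(a) For the class $v_n$, the right hand side of \eqref{BG} is
$$
\tfrac16m^3-\tfrac13(2s_0+Kr)m+\tfrac12C(r+1)m+O(\tfrac1n)\ \le\ \tfrac16m^3-\tfrac13m+O(\tfrac1n).
$$
This is less than $d(v_n)$ for $n\gg0$.

(b) By \eqref{est} and \eqref{ab} the objects $F_\pm$ are sheaves with $\mu^-\ge0$, so both have $c=0$. Neither has a subsheaf of dimension $\le1$, so both lie in $\cS$ and are parts of $v$. Since $\lambda(F_-)\le0$, \eqref{part} gives $F_-=0$.

We prove $\Ext^2(F,L)=0$ by induction on $r$. There are finitely many classes of parts, so we may assume it for all parts of rank $<r$. It remains to treat $[F]=v$. An element of $\Ext^2(F,L)$ defines $E\in\cC$ of class $v_n$, with $\cH^{-1}E=L$ and $\cH^0E=F$. If $E_-$ were a sheaf then $E\to E_-$ would factor through $F=F_+$. Then $E_-$ would vanish, contradicting $\lambda(E)=0$. So Lemma \ref{num} applies. It shows that $L\to\cH^{-1}E_-$ is an isomorphism and that $Q=\cH^0E_-$ is a part of $v$. By (a) we have $E_+\ne0$, so $\rk Q<r$. By induction $E_-\cong L[1]\oplus Q$. Hence $L[1]\to E$ splits.

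(c) Let $E$ be such a sheaf. Then $c(E)\le m$, and \eqref{est}, \eqref{ab} force equality. So Lemma \ref{num} applies. By (b), $E_-\cong L[1]\oplus Q$ with $Q=Q_+$, so $Q=0$. Thus $E$ is the cokernel of an injection $L\to E_+$.

Conversely, let $E=F/L$. By (b), $E_+=F$ and $E_-=L[1]$. Also $\mu^-(E)\ge0$, so it remains to check that the torsion of $E$ lies in $\cF_t$. A nonzero rank 0 subsheaf of $E$ is $F_1/L$, with $L\subsetneq F_1\subseteq F$ of rank 1. As $L$ is reflexive, $-m<c(F_1)\le0$.
\begin{itemize}
\item If $c(F_1)<0$ then $c(F_1)\in(a,b)$ by discreteness, so $\lambda(F_1)<0<\lambda(L)$ by \eqref{rk1}.
\item If $c(F_1)=0$ and $r\ge2$ then $\lambda(F_1)\le K\le\lambda(L)$.
\item If $c(F_1)=0$ and $r=1$ then $\lambda(F_1)\le\lambda(F)=\lambda(L)$.
\end{itemize}
In each case $\nu(F_1/L)\le t$, as required.

(d) Let $r=1$ and let $E$ be slope semistable of class $v_n$. Then $\nu(E)=t$, so $E\in\cT$. By (a), $E_+\ne0$. It cannot be a subsheaf of $E$, so $\cH^{-1}E_-\ne0$ and $E=F/L$ by (c). The strict inequality in the first case above shows $E$ is stable. Finally, for $r=1$ there is no induction, and the estimates use only a lower bound for $d_0$.
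\end{proof}

\section{Rank 1 sheaves with large $\ch_3$ are unstable}\label{halphen}

In this section we normalise at $0$. Fix a rank 1 class $u$ with $c(u)=0$, a rank 0 class $\alpha$ with $p:=c(\alpha)>0$, and an integer $N$. We consider the classes
\begin{equation}\label{eta}
\eta\ =\ u+\alpha(-n)-j\,\pt,\qquad j\le N.
\end{equation}
They satisfy $c(\eta)=p$, $s(\eta)=-pn+O(1)$ and $d(\eta)\ge\frac12pn^2-O(n)$. Put
$$
\epsilon:=\frac1{4hp}\le\frac14,\qquad t:=-(1-\epsilon)n,
$$
and choose $K$ so that $\lambda(\eta)=0$. Then $K=\frac n{4h}+O(1)$ and $b\to-\frac1{4h(1-\epsilon)}$. So for $n\gg0$,
\begin{equation}\label{ab2}
-\tfrac1h<b<0\qquad\text{and}\qquad c^b(\eta)<b-a.
\end{equation}
The inequality \eqref{BG} for this $\lambda$ does not rule out the class $\eta$. We use it instead for a subsheaf and a different weak stability condition.

\begin{Prop}\label{empty}
For $n\gg0$ and all $j\le N$, no sheaf $E\in\cT$ of class $\eta$ is $\lambda$-semistable.
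\end{Prop}

\begin{proof}
Suppose $E$ is such a sheaf. Put $t':=-\frac n2>t$, $\phi:=s-t'c$ and $f(x):=\frac12x^2-t'x$. Then $\phi\le0$ on $\cF_{t'}$, and $f$ is increasing for $x\ge t'$.

Among the quotients $Q\in\cF_{t'}$ of $E$ with $c(Q)\le\frac n2$, including $0$, choose one with $c(Q)$ maximal. Let $E'$ be the kernel. Its torsion lies in $\cF_t\subseteq\cF_{t'}$, and its torsion-free quotient has slope $\mu'\ge-c(Q)\ge t'$. For $n\gg0$,
$$
f(\mu')\ \ge\ \phi(E')\ \ge\ \phi(E)\ =\ -\tfrac12pn+O(1)\ >\ f(-2p).
$$
So $\phi(E')=f(b')$ for some $b'$ with $-2p<b'\le\mu'\le p$. Put $K':=-f(b')=O(n)$. The data \eqref{lambda} attached to $(t',K')$ are $a'=-n-b'$, $b'$ and $\lambda'=\phi+K'\rk$. They satisfy $\lambda'(E')=0$ and $c^{b'}(E')<3p<b'-a'$.

We check the remaining hypothesis of Corollary \ref{test} for $E'$. Its rank 0 subsheaves have $\lambda'=\phi\le0$. Suppose $F\subseteq E'$ has rank 1, with $\mu^-(F)\ge b'$ and $\lambda'(F)>0$. Then $\phi(E'/F)<0$, so the last Harder-Narasimhan factor $E'/E''$ of $E'/F$ lies in $\cF_{t'}$. Hence $E/E''\in\cF_{t'}$, and
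$$
c(Q)\ <\ c(E/E'')\ \le\ p-c(F)\ <\ 3p.
$$
This contradicts the choice of $Q$. So \eqref{BG} holds for $E'$, giving
\begin{equation}\label{dE}
d(E')\ \le\ -\tfrac13n\,s(E')+O(n)\ \le\ \tfrac12t\,s(E')+O(n).
\end{equation}
The second step uses $s(E')\le\frac12\mu'^2=O(1)$ and $-\frac12t\ge\frac13n$.

Next, $c(Q)<3p$. If $Q\ne0$, its last Harder-Narasimhan factor is a quotient of $E$ in $\cA_t$, because the kernel has $\mu^-\ge\mu'>t$. So by $\lambda$-semistability the Harder-Narasimhan slopes $\nu_i$ of $Q$ all lie in $[t,0)$, and $\nu_i^2\le t\nu_i$. Adding up Proposition \ref{bounds}(c) over the factors gives $d(Q)\le\frac12t\,s(Q)+O(1)$. Together with \eqref{dE},
$$
d(\eta)\ \le\ \tfrac12t\,s(\eta)+O(n)\ =\ \tfrac12(1-\epsilon)pn^2+O(n).
$$
This is false for $n\gg0$.
\end{proof}

\section{Invariants and factorisation formulae}\label{inv}

\subsection*{Hall algebra}
We use Joyce's Hall algebra of $\mathrm{Coh}(X)$, and of $\cA_t$ for $t\in\Q$, as set up in \cite[Section 4]{FT2}. The left factor of a product $*$ is the subobject. For a constructible class of objects $\mathcal B$ we write $1_{\mathcal B}$ for its indicator function, graded by $K(X)$. The two algebras agree on sheaves with $\mu^->t$. We need three facts, none of which involves a Bogomolov-Gieseker inequality.

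First, the virtually indecomposable stack functions form a Lie subalgebra. Let $\mathfrak g$ be the Lie algebra with basis $\xi_\gamma$, $\gamma\in K(X)$, and bracket
$$
[\xi_\gamma,\xi_\delta]=\langle\gamma,\delta\rangle\,\xi_{\gamma+\delta},\qquad\langle\gamma,\delta\rangle:=(-1)^{\chi(\gamma,\delta)-1}\chi(\gamma,\delta).
$$
Integration against the Behrend function is a graded Lie algebra homomorphism $\Psi$ from the virtual indecomposables to $\mathfrak g$. This is \cite[Theorem 5.14]{JS}, extended to $\cA_t$ by \cite{To2}. Our $\xi_\gamma$ are the negatives of the basis elements in \cite{JS}, so a rigid simple object counts $+1$.

Second, take the indicator function of the slope semistable sheaves of a given dimension and slope, including $0$. Its logarithm $\sum_\gamma\varepsilon(\gamma)$ is virtually indecomposable \cite[Theorem 8.7]{Jo}. We define $\Js(\gamma)\in\Q$ by
$$
\Psi(\varepsilon(\gamma))\ =\ \Js(\gamma)\,\xi_\gamma.
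$$
It vanishes unless $\gamma$ is allowed. It equals $\J(\gamma)$ when all slope semistable sheaves of class $\gamma$ are slope stable, for instance in rank 1.

Third, slope stability dominates Gieseker stability. So \cite[Theorem 5.18]{JS} gives
\begin{equation}\label{gies}
\J(\gamma)\ =\sum_{\gamma_1+\dots+\gamma_k=\gamma}c(\gamma_1,\dots,\gamma_k)\prod_{i=1}^k\Js(\gamma_i),
\end{equation}
with explicit coefficients depending only on the type. The $\gamma_i$ are allowed classes of the same dimension and slope as $\gamma$, so the sum is finite by Lemma \ref{finite}.

\subsection*{Factorisation}
Let $\eta$ be either the class $v_n$ of Section \ref{cok} or the class \eqref{eta}, each with its own normalisation and its own $\lambda$. We work with $P$-graded series, modulo the ideal of degrees $\gamma$ with $\eta-\gamma\notin P$. By Lemma \ref{finite} finitely many degrees remain, and the part in nonzero degrees is nilpotent.

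By induction on the degree, any series with constant term 1 is uniquely a product $g_+g_-$, with $g_+-1$ supported in degrees with $\lambda>0$ and $g_--1$ in nonzero degrees with $\lambda\le0$. A graded nilpotent Lie algebra is the direct sum of the two corresponding subalgebras, so the same factorisation exists uniquely in its group.

Harder-Narasimhan filtrations for slope stability express $1_\cT$ as an ordered product of exponentials of virtual indecomposables. The group homomorphism induced by $\Psi$ sends it to
\begin{equation}\label{Phi}
\Phi\ :=\ \prod_{x\le t}\exp\bigg(\sum_{\rk\gamma=0,\ \nu(\gamma)=x}\Js(\gamma)\,\xi_\gamma\bigg)\cdot\prod_{x\ge0}\exp\bigg(\sum_{\rk\gamma>0,\ \mu(\gamma)=x}\Js(\gamma)\,\xi_\gamma\bigg),
\end{equation}
where $x$ decreases from left to right in each product. By uniqueness, the two factors of $1_\cT$ are also exponentials of virtual indecomposables, and they map to the two factors of $\Phi=\Phi_+\Phi_-$.

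To identify them geometrically, put
$$
\cT_\pm:=\{E\in\cT\colon E=E_\pm\},\qquad\cD:=\{E\in\cT\colon\cH^{-1}E_-\ne0\}.
$$
In the remaining degrees $\cD$ is described by Proposition \ref{JS}(c) when $\eta=v_n$. For the class \eqref{eta} it is empty, by \eqref{est} and \eqref{ab2}.

\begin{Lem}\label{fact}
We have $1_\cT=1_{\cT_+}*1_{\cT_-}+1_\cD$. Every product of homogeneous components of $1_{\cT_-}$ of total degree $\eta$ is zero.
\end{Lem}

\begin{proof}
Let $E\in\cT\smallsetminus\cD$. Then $E_\pm$ are sheaves with $\mu^-\ge b$, hence with $\mu^-\ge0$ by \eqref{ab} or \eqref{ab2}. The torsion of $E_+\subseteq E$ lies in $\cF_t$. So does the torsion of $E_-$, since its subsheaves are subobjects of $E_-$ in $\cA_t$. Thus $E_\pm\in\cT_\pm$. Conversely, an extension $E$ of an object of $\cT_-$ by an object of $\cT_+$ lies in $\cT\smallsetminus\cD$, and these two objects are $E_-$ and $E_+$.

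This proves the identity, provided $\cT_\pm$ are constructible. That follows by induction on the degree $\gamma$. Remove from $\cT$ the locus $\cD$ and the extensions with both pieces nonzero. What is left is $\cT_+$ if $\lambda(\gamma)>0$, and $\cT_-$ otherwise.

A nonzero product of total degree $\eta$ would give, by direct sum, an object of $\cT_-$ of class $\eta$. As $\lambda(\eta)=0$ it would be $\lambda$-semistable, contradicting Proposition \ref{JS}(a) or \ref{empty}.
\end{proof}

\subsection*{Two identities}

\begin{Thm}\label{lower}
Let $v$, $n\gg0$ and $\lambda$ be as in Section \ref{cok}. Then
\begin{equation}\label{closed}
\tau\sum_{v_1+\dots+v_k=v}\frac{(-1)^{k-1}}{k!}\prod_{i=1}^k\big\langle v_i,\ v_1+\dots+v_{i-1}-[\cO(-n)]\big\rangle\,\Js(v_i)\ =\ \big[\xi_{v_n}\big]\log\Phi_-\,.
\end{equation}
The $v_i$ run over classes of positive rank with the same slope as $v$, and $[\xi_{v_n}]$ denotes the coefficient of $\xi_{v_n}$.
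\end{Thm}

\begin{proof}
We first show that in the Hall algebra of $\cA_t$, in the degrees $v_n-\gamma$ with $\gamma\in P_0$,
\begin{equation}\label{comm}
1_\cD\ =\ 1_\cS*1_{\cL[1]}-1_{\cL[1]}*1_\cS.
\end{equation}
The first product parameterises the cones $E$ of maps $L\to F$, with $F$ a part of $v$. Each occurs once, because $F=E_+$. By Proposition \ref{JS}(c) these cones are the objects of $\cD$ together with the sums $F\oplus L[1]$. The second product parameterises complexes with $\cH^{-1}=L$ and $\cH^0=F$. By Proposition \ref{JS}(b) these are the same sums. This proves \eqref{comm}.

Put $Y:=1_\cS^{-1}*1_\cD$. In our truncation it is supported in degrees $v_n-\gamma$ with $\gamma$ a part of $v$. By \eqref{part} these have $\lambda<0$, except for $v_n$ itself. Only parts of $v$ can multiply $Y$ nontrivially, and in their degrees $\cT_+=\cS$ by Proposition \ref{JS}(b). So $1_{\cT_+}*Y=1_\cD$, and Lemma \ref{fact} gives
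$$
1_\cT\ =\ 1_{\cT_+}*\big(1_{\cT_-}+Y\big).
$$
This is therefore the factorisation of $1_\cT$ by the sign of $\lambda$.

Only components with $\lambda=0$ contribute to $\log(1_{\cT_-}+Y)$ in degree $v_n$. By Lemma \ref{fact} and \eqref{comm}, in this degree it equals
$$
Y\ =\ 1_{\cL[1]}-1_\cS^{-1}*1_{\cL[1]}*1_\cS\ =\ \big(1-e^{-\ad\log1_\cS}\big)1_{\cL[1]}.
$$
Now apply $\Psi$, using $\Psi(1_{\cL[1]})=\tau\,\xi_{-[\cO(-n)]}$.
\end{proof}

The term $k=1$ of \eqref{closed} is a nonzero multiple of $\Js(v)$ for $n\gg0$. All other invariants in it have rank $<r$. When $r=1$ we have $\Phi_-=\Phi$, and \eqref{closed} becomes
\begin{equation}\label{one}
\Js(v_n)\ =\ (-1)^{\chi(v(n))-1}\,\tau\,\chi(v(n))\,\Js(v).
\end{equation}

\begin{Thm}\label{prod}
Let $\eta$, $t$ and $n\gg0$ be as in Section \ref{halphen}. Then
\begin{equation}\label{zero}
\sum_{u'+\alpha_1+\dots+\alpha_k=\eta}\frac{\Js(u')}{\prod_xk_x!}\ \prod_{i=1}^k\big\langle\alpha_i,\ u'+\alpha_1+\dots+\alpha_{i-1}\big\rangle\,\Js(\alpha_i)\ =\ 0.
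\end{equation}
Here $k\ge0$, and $u'$ has rank $1$ and $c(u')\ge0$. The $\alpha_i$ have rank $0$, $c(\alpha_i)>0$ and $\nu(\alpha_1)\le\dots\le\nu(\alpha_k)\le t$. The number of $\alpha_i$ with $\nu=x$ is $k_x$.
\end{Thm}

\begin{proof}
Let $I$ be the indicator function of the torsion-free rank 1 sheaves with $c\ge0$. Let $T_\pm$ be the rank 1 part of $1_{\cT_\pm}$. Nonzero sheaves in $\cT_+$ have $\lambda>0$, so they have positive rank. Since $\cD$ is empty, Lemma \ref{fact} says in rank 0 that $1_{\cT_-}=1_{\cF_t}$. In rank 1 it says $1_{\cF_t}*I=T_+*1_{\cF_t}+T_-$. Hence
$$
1_{\cF_t}*I*1_{\cF_t}^{-1}\ =\ T_++T_-*1_{\cF_t}^{-1}.
$$
In degree $\eta$ the first term on the right vanishes because $\lambda(\eta)=0$, and the second by Lemma \ref{fact}. On the left, write $1_{\cF_t}$ as an ordered product of exponentials, so that the conjugation becomes a composition of operators $e^{\ad}$. Applying $\Psi$ gives \eqref{zero}.
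\end{proof}

\section{Linearising}\label{lin}

Fix a type and an integer $C$. Let $R$ be the commutative $\Q$-algebra with one generator $x_\gamma$ for each class of positive rank, or of rank 0 with $c>0$, and the following relations.
\begin{itemize}
\item $x_\gamma=0$ if $\gamma$ is not allowed.
\item $x_{\gamma(1)}=x_\gamma$, and $x_{ue^D}=x_u$ for $u$ of rank 1 and any divisor $D$.
\item $x_{[\cO]}=\tau$, and $x_{[\cO]+j\,\pt}=0$ for $j>0$.
\item The identities \eqref{closed} and \eqref{zero} with $x_\gamma$ in place of $\Js(\gamma)$, for all $n$ beyond the thresholds of Sections \ref{cok} and \ref{halphen}.
\end{itemize}
Every $X$ of this type for which $C$ is a constant defines a homomorphism $R\to\Q$, $x_\gamma\mapsto\Js(\gamma)$.

\begin{Thm}\label{span}
$R$ is spanned as a $\Q$-vector space by the $x_u$ with $\rk u=1$ and $\ch_1(u)=0$.
\end{Thm}

\subsection*{Summing over points}
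For $u$ of rank 1 and $\alpha$ of rank 0 with $c(\alpha)>0$, set
$$
I_u:=\sum_{j\in\Z}x_{u-j\,\pt}\,q^j,\qquad S_\alpha:=\sum_{j\in\Z}(-1)^jx_{\alpha-j\,\pt}\,q^j,\qquad\theta:=q\frac d{dq}\,.
$$
These are Laurent series by Lemma \ref{finite}. Up to a power of $q$, every nonzero $I_u$ is one of the series $I_\beta:=I_{(1,0,-\beta,0)}$. Here $\beta$ lies in the set $B$ of curve classes with $H.\beta\ge0$ which satisfy Proposition \ref{bounds}(b). Pick a basis $G_1,\dots,G_l$ of $H^\perp$ and order $B$ lexicographically by $(H.\beta,\,G_1.\beta,\dots,G_l.\beta)$. Only finitely many elements of $B$ have bounded degree, so this is a well-ordering $\prec$.

Let $M\subseteq R((q))$ be the $q$-adic closure of the $\Q[q^{\pm1}]$-span of the $I_\beta$, and put
$$
A\ :=\ \{f\in R((q))\ \colon\ fM\subseteq M\}.
$$
This is a closed $\Q[q^{\pm1}]$-subalgebra. A series $f$ lies in it if and only if $fI_\beta\in M$ for all $\beta\in B$.

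\begin{Prop}\label{key}
$S_\alpha$ and $\theta S_\alpha$ lie in $A$ for all $\alpha$.
\end{Prop}

\begin{proof}
We show that $I_\beta S_\alpha$ and $I_\beta\,\theta S_\alpha$ lie in $M$. We induct on $p=c(\alpha)$. For fixed $p$ we induct on $\beta\in B$, treating all $\alpha$ with $c(\alpha)=p$ at once.

Fix $N$. We will choose $D\in H^\perp$ below, independently of $n$. Put $u:=e^D(1,0,-\beta,0)$ and take $n\gg0$. Multiply \eqref{zero} for the class \eqref{eta} by $q^j$ and sum over $j\le N$. For $\alpha_i$ of rank 0 and $\gamma$ of rank 1 we have $\chi(\alpha_i-j\,\pt,\,\gamma-j'\pt)=\chi(\alpha_i,\gamma)+j$. So the result is
\begin{equation}\label{series}
\sum\ \pm\frac{I_{u'}}{\prod_xk_x!}\ \prod_{i=1}^k\big((\theta+\chi_i)S_{\alpha_i}\big)\ \equiv\ 0\mod q^{N+1},
\end{equation}
where $\chi_i:=\chi(\alpha_i,\,u'+\alpha_1+\dots+\alpha_{i-1})$. The sum is over decompositions of $u+\alpha(-n)$ as in Theorem \ref{prod}, up to moving points between the summands. By Lemma \ref{finite} only finitely many terms are nonzero modulo $q^{N+1}$. We discard the others.

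A term with all $c(\alpha_i)<p$ lies in $M$ by the first induction. Since $c(u')\ge0$, any other term has $k=1$, $c(\alpha_1)=p$ and $c(u')=0$. As it is nonzero modulo $q^{N+1}$, we may adjust $u'$ and $\alpha':=\alpha_1(n)$ by points so that both are allowed and
\begin{equation}\label{dec}
u'(n)+\alpha'\ =\ u(n)+\alpha-j\,\pt\qquad\text{for some }j\le N.
\end{equation}
Put $\delta:=s(u)-s(u')\in\frac1{2h}\Z$. Then $\delta\ge s(u)$, and \eqref{dec} gives
\begin{equation}\label{sd}
s(\alpha')=s(\alpha)+\delta,\qquad d(\alpha')+d(u')\ \ge\ n\delta-O(1).
\end{equation}
Write $u'=e^{D'}(1,0,-\beta',z)$ with $D'\in H^\perp$ and $\beta'\in B$. We restrict these data in three steps.

\textbf{Step 1: $\delta\le0$.} The condition $\nu(\alpha_1)\le t$ says $\delta\le\frac n{4h}+O(1)$. Since $p\ge\frac1h$, Proposition \ref{bounds} gives
$$
d(\alpha')+d(u')\ \le\ \big(\tfrac12+\tfrac43\big)h\delta^2+O(|\delta|+1)\ \le\ 2h\delta^2+O(1).
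$$
By \eqref{sd}, $\delta(n-2h\delta)\le O(1)$. But if $\delta>0$ the left hand side is at least $\frac1{2h}\big(\frac n2-O(1)\big)$. So $\delta\le0$.

\textbf{Step 2: $D'=D$.} By Step 1, $\frac12|D'|^2+\frac1hH.\beta'=-s(u')\le-s(u)$. So $(D',\beta')$ lies in a finite set independent of $n$, and $d(u')\le O(1)$. By \eqref{dec} and \eqref{sd}, $\ch_1(\alpha')$ and $s(\alpha')$ are bounded, while
$$
\ch_2(\alpha')=nH(D-D')+O(1),\qquad d(\alpha')\ge n\,s(u)-O(1).
$$
Suppose $D'\ne D$. Pick an integer $e$, independent of $n$, with $e|D-D'|^2+s(u)\ge1$. For $G:=e(D'-D)$ we get $d(\alpha'e^G)\ge n-O(1)$. This contradicts Proposition \ref{bounds}(c), which bounds $d(\alpha'e^G)$ by $O(1)$.

\textbf{Step 3: $\beta'\preceq\beta$.} Now $h\delta=H.(\beta'-\beta)\le0$. Suppose $\beta'\succ\beta$. Then $\delta=0$, and \eqref{dec} gives
$$
\ch_3(\alpha')+z\ \ge\ \ch_3(\alpha)+D.(\beta'-\beta)-N.
$$
The classes $\alpha'$ and $(1,0,-\beta',z)$ are allowed, and have the same $(\rk,c,s)$ as $\alpha$ and $(1,0,-\beta,0)$. So the left hand side has an upper bound independent of both $D$ and $n$. There are finitely many $\beta'\succ\beta$ in $B$ of the same degree as $\beta$. We choose
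$$
D\ =\ \kappa^lG_1+\kappa^{l-1}G_2+\dots+\kappa G_l,
$$
with $\kappa$ so large that $D.(\beta'-\beta)$ violates this bound for all of them. Then $\beta'\preceq\beta$.

\smallskip
The terms with $\beta'\prec\beta$ lie in $M$ by the second induction. The only term with $\beta'=\beta$ comes from the decomposition $u+\alpha(-n)$ itself, which occurs in the sum because $\nu(\alpha)-n\le t$. So \eqref{series} gives
$$
I_\beta\cdot\big(\theta+\chi(\alpha(-n),u)\big)S_\alpha\ \in\ M+q^{N+1}R[[q]].
$$
Here $\chi(\alpha(-n),u)=-\frac12hpn^2+O(n)$ is not constant in $n$. Using two large values of $n$, we find that $I_\beta S_\alpha$ and $I_\beta\,\theta S_\alpha$ each lie in $M+q^{N+1}R[[q]]$. Since $N$ is arbitrary and $M$ is closed, they lie in $M$.
\end{proof}

\subsection*{Extracting coefficients}

\begin{proof}[Proof of Theorem \ref{span}]
Let $u=(1,0,-\beta,0)$ with $\beta\in B$, and fix $N$. By Proposition \ref{JS}(d), for $n\gg0$ the relation \eqref{one} holds for all the classes $u-j\,\pt$ with $j\le N$. That is,
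$$
S_{u-[\cO(-n)]}\ \equiv\ \pm\,\tau\big(\theta-\chi(u(n))\big)I_\beta\mod q^{N+1}.
$$
The left hand side is in $A$ by Proposition \ref{key}. Using two values of $n$ and letting $N\to\infty$ shows that $I_\beta$ and $\theta I_\beta$ lie in $A$. In particular $M\subseteq A$.

The series $I_0\in A$ is $\tau+O(q)$. Since $A$ is closed, it contains $I_0^{-1}$. So $1=I_0^{-1}I_0\in M$, and hence $A\subseteq M$. Thus $M=A$ is a ring containing all the $I_\beta$, $\theta I_\beta$ and $S_\alpha$. Since $\theta$ is a continuous derivation, $\theta M\subseteq M$.

Let $f=\sum_{j\ge j_0}f_jq^j\in M$. Given $N$, choose a polynomial $\pi$ over $\Q$ with $\pi(0)=1$ which vanishes at all nonzero integers in $[j_0,N]$. Then $\pi(\theta)f\equiv f_0$ modulo $q^{N+1}$. Hence $f_0\in M$. So the subring $M\cap R$ contains all generators $x_\gamma$ of rank $0$ or $1$. By \eqref{closed} and induction on the rank, these generate $R$. Therefore $R\subseteq M$.

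Finally, by the definition of $M$, the constant term of any of its elements is a finite $\Q$-linear combination of coefficients of the $I_\beta$.
\end{proof}

\subsection*{Universality}
By \eqref{gies}, $\J(v)$ or any product of such invariants is the image of an element of $R$ that does not depend on $X$. Theorem \ref{span} writes this element as $\sum_ia_ix_{u_i}$. This is the first equality of \eqref{linear}, for every $X$ of the given type for which $C$ is a constant. The second equality and the absence of strictly semistable sheaves follow from \eqref{one} and Proposition \ref{JS}(d).

The thresholds for $n$ are computable, and Lemma \ref{finite} restricts each of the sums \eqref{gies}, \eqref{closed}, \eqref{zero} to a computable finite set. So the relations of $R$ can be enumerated, and a search for the identity just proved terminates. This is the algorithm promised in the introduction.

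It remains to remove the dependence on $C$. By Matsusaka's big theorem, the polarised 3-folds of a given type lie in finitely many connected families. Choose one member of each family, and let $C$ be a constant for all of these members. This $C$ depends only on the type. The invariants $\J$ are deformation invariant \cite[Corollary 5.28]{JS}, so the resulting formula \eqref{linear} holds for every $X$ of that type. This completes the proof of Theorem \ref{main}.\hfill$\square$

\begin{proof}[Proof of Corollary \ref{indep}]
The automorphism group of a type is finite, since it acts faithfully on the definite lattice $H^\perp$. With finitely many families, this leaves finitely many rank 1 theories, say $k$. With $C$ as above they are realised by homomorphisms $R\to\Q$. These are pairwise distinct, so their product $R\to\Q^k$ is surjective. By Theorem \ref{span} there are rank 1 classes $u_1,\dots,u_k$ with $\ch_1=0$ such that the $x_{u_i}$ map to a basis of $\Q^k$.

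So the $k$ theories are linearly independent, and every $\Q$-valued function on the set of them is a linear combination of the $\J(u_i)$. By \eqref{one} it is also a linear combination of the $\J(\alpha_i)$, where $\alpha_i=u_i-[\cO(-n)]$ and $n\gg0$.
\end{proof}

\end{document}
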